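\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
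\DeclareMathOperator{\Id}{Id}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Local and Generic Magnetic Rigidity]{Local and Generic Magnetic Marked Length Spectrum Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented surface and let $(g,\kappa)$ be a magnetic system on $M$ whose flow is Anosov. We show that the marked length spectrum determines $(g,\kappa)$ up to isotopy among nearby systems if and only if $\kappa$ and the Gaussian curvature are not both constant. We also show that, outside a set of infinite codimension, it determines $(g,\kappa)$ among all Anosov magnetic systems. No assumption is made on the area, the magnetic flux, or the sign of the curvature. This extends the deformation rigidity theorem of Marshall Reber \cite{MR}.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection*{Motivation and Main Results}
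Fix a closed connected oriented surface $M$. A \emph{magnetic system} is a pair $m=(g,\kappa)$ made of a smooth Riemannian metric and a function $\kappa\in C^\infty(M)$, the \emph{intensity}. Its \emph{magnetic geodesics} are the unit speed solutions of
\[
\frac{D\dot\gamma}{dt}=\kappa(\gamma)\,i\dot\gamma,
\]
where $i$ is the positive quarter turn. They define the \emph{magnetic flow} on the unit tangent bundle. We write $K$ for the Gaussian curvature and $\Omega$ for the area form. The number $\int_M\kappa\Omega$ is the \emph{flux}, and $m$ is \emph{homogeneous} if both $K$ and $\kappa$ are constant.

Let $\cA$ be the set of systems whose flow is Anosov. It is open in the $C^\infty$ topology, which we use throughout. For $m\in\cA$, each non-trivial free homotopy class contains exactly one closed magnetic geodesic, and the \emph{marked length spectrum} records its length. Two systems are \emph{isospectral} if their marked length spectra agree. They are \emph{isotopic} if one is the pullback of the other by a diffeomorphism isotopic to the identity. We call $m\in\cA$ \emph{rigid} if every system in $\cA$ isospectral to $m$ is isotopic to $m$, and \emph{locally rigid} if this holds for the systems in some neighborhood of $m$. Our main result is the following.

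\begin{thm}\label{thm:main}
Let $M$ be a closed connected oriented surface.
\begin{enumerate}[\upshape(a)]
\item An Anosov magnetic system on $M$ is locally rigid if and only if it is not homogeneous.
\item The Anosov magnetic systems which are not rigid have infinite codimension. That is, for every $d\geq1$ they are covered by countably many closed sets $\cB_j\subset\cA$ with the following property: there is a $d$-dimensional subspace $E_j\subset C^\infty(M)$ such that $\cB_j$ meets each affine space $\{g\}\times(\kappa+E_j)$ in at most one point.
\end{enumerate}
In particular, rigid systems are residual in $\cA$. Moreover, for every metric $g$, the system $(g,\kappa)$ is rigid for a residual subset of the intensities $\kappa$ with $(g,\kappa)\in\cA$.
\end{thm}

Part (a) leads to a complete list of the isospectral deformations.

\begin{cor}\label{cor:deform}
Let $\{(g_s,\kappa_s)\mid s\in(-\epsilon,\epsilon)\}$ be a continuous (respectively smooth) family in $\cA$ along which the set of lengths of closed magnetic geodesics does not change. There is a continuous (respectively smooth) family of diffeomorphisms $f_s$ with $f_0=\Id$ for which one of the following holds.
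\begin{enumerate}[\upshape(i)]
\item We have $f_s^*g_s=g_0$ and $f_s^*\kappa_s=\kappa_0$ for all $s$.
\item Each $(g_s,\kappa_s)$ is homogeneous, with $f_s^*(K_sg_s)=K_0g_0$ and $K_s+\kappa_s^2=K_0+\kappa_0^2$.
\end{enumerate}
Conversely, families of either kind are isospectral.
\end{cor}

\begin{rem}
Marshall Reber \cite[Theorem 1.1]{MR}, adapting Guillemin and Kazhdan \cite{GK}, obtained (i) for smooth families with negative magnetic curvature and constant area. Negative magnetic curvature implies the Anosov property \cite{W}. In case (ii), constant area forces $K_s=K_0$, and then $\kappa_s=\kappa_0$ by continuity. Thus Corollary \ref{cor:deform} contains that theorem.
\end{rem}

For Anosov geodesic flows on surfaces, marked length spectrum rigidity is due to Guillarmou, Lefeuvre, and Paternain \cite{GLP}. The magnetic problem goes back to Grognet \cite{Gro}. The strongest earlier result we know of is by Assenza, De Simoi, Marshall Reber, and Terek \cite{ADMT}, building on Echevarr\'ia Cuesta \cite{EC}: isospectral Anosov systems are isotopic if they also have the same area and the same flux. Conjugacy of the flows gives one relation between these two numbers \cite{Pat06,ADMT}, and the homogeneous systems show that the two extra hypotheses cannot simply be deleted. Theorem \ref{thm:main} removes both of them, locally at every other system and globally outside a set of infinite codimension. In a different direction, Beaufort, Mu\~noz-Thon, and Richardson \cite{BMR} prove local rigidity for the marked \emph{action} spectrum of exact systems. As they point out, the linearization of the action is a ray transform, while that of the length is not.

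In \cite{MR} it is asked whether the marked length spectrum and the area determine a system of negative magnetic curvature. The homogeneous pairs $(g,\pm\kappa)$ are exceptions \cite{ADMT}. By part (b), the answer is yes for a generic system, even without the area. We do not show that the exceptional set consists only of the homogeneous systems, so the following remains open.

\begin{question}
Is every non-homogeneous Anosov magnetic system rigid?
\end{question}

The proof has two steps. Isospectral flows are smoothly conjugate, and we first linearize the conjugacy equation, compute its kernel, and prove a stability estimate. This gives (a). We then consider two isospectral systems which are not isotopic, and which may be far apart. We show that the conjugacy cannot match their vertical directions, even after sliding along orbits. It follows that infinitely many independent perturbations of one system cannot be matched by perturbing the other. This gives (b).

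\subsection*{Organization}
\begin{itemize}
\item Section \ref{sec:prelim} fixes notation, states the results we quote, and prepares two microlocal estimates.
\item Section \ref{sec:outline} states five lemmas and deduces Theorem \ref{thm:main} and Corollary \ref{cor:deform} from them.
\item Section \ref{sec:proof} proves the five lemmas.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Geometry of $SM$}
Let $\pi:SM\to M$ be the bundle of oriented tangent lines, which we identify with the unit tangent bundle of every metric. A metric gives the geodesic, horizontal, and vertical vector fields $X,X^\perp,V$ and the dual $1$-forms $\alpha,\beta,\psi$. They satisfy
\begin{gather*}
[V,X]=X^\perp,\quad [V,X^\perp]=-X,\quad [X,X^\perp]=KV,\\
d\alpha=\psi\wedge\beta,\quad d\beta=-\psi\wedge\alpha,\quad d\psi=-K\alpha\wedge\beta.
\end{gather*}
Functions on $M$ are regarded as functions on $SM$. The magnetic flow $\varphi_t$ is generated by $F=X+\kappa V$ and preserves $\Sigma=\alpha\wedge\beta\wedge\psi=-\alpha\wedge d\alpha$. Set $\sigma=\kappa\Omega$ and $\nu=\psi-\kappa\alpha$, and let $\K=K-X^\perp\kappa+\kappa^2$ be the magnetic curvature. Then
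\begin{equation}\label{eq:structure}
\begin{gathered}
L_F\alpha=\kappa\beta,\qquad L_F\beta=\nu,\qquad [F,X^\perp]=-\kappa F+\K V,\\
\omega\coloneqq\iota_F\Sigma=\beta\wedge\nu=-d\alpha+\pi^*\sigma.
\end{gathered}
\end{equation}
The metric $e^{2u}g$ has the same vertical field as $g$, and its geodesic field is $e^{-u}(X+(X^\perp u)V)$. Hence a variation $(2\dot u g,\dot\kappa)$ of $(g,\kappa)$ changes the generator by
\begin{equation}\label{eq:Fdot}
\dot F=-\dot uF+(X^\perp\dot u+\kappa\dot u+\dot\kappa)V.
\end{equation}

We may assume that $\cA\neq\emptyset$. Then $M$ has genus at least two \cite{Ghys}, and $\pi^*:H^1(M,\R)\to H^1(SM,\R)$ is an isomorphism by the Gysin sequence. Choose a smooth family of hyperbolic metrics $\bar g_y$, $y\in\R^{-3\chi(M)}$, forming a section over Teichm\"uller space \cite{EE,Tromba}, and put
\[
\cX=\{(e^{2u}\bar g_y,\kappa)\mid y\in\R^{-3\chi(M)},\ u,\kappa\in C^\infty(M)\}.
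\]
We treat $(y,u,\kappa)$ as linear coordinates on $\cX$. Each system is isotopic to exactly one element of $\cX$, by a unique diffeomorphism. Both depend continuously on the system, and smoothly along smooth families. If a Lie derivative $L_Zg$ is tangent to the family of metrics $e^{2u}\bar g_y$, then $Z=0$.

\subsection*{Anosov Magnetic Flows}
The flow of a system in $\cA$ is transitive, since it preserves volume. It is orbit equivalent to a hyperbolic geodesic flow \cite{Ghys}, so distinct closed orbits are not freely homotopic. We write $\R F\oplus E^s\oplus E^u$ for its Anosov splitting.

\begin{thm}\label{thm:known}
Let $m,m'\in\cA$.
\begin{enumerate}[\upshape(i)]
\item The field $V$ is everywhere transverse to $\R F\oplus E^s$ and to $\R F\oplus E^u$ \cite{PP,Pat94}.
\item If $m$ and $m'$ are isospectral, then $h_*F'=F$ for a smooth diffeomorphism $h$ of $SM$ homotopic to the identity \textup{(\cite[Theorem 1.1]{GRH}; see \cite[Section 1]{ADMT})}.
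\item If $m$ and $m'$ are isospectral and have equal areas and equal fluxes, then they are isotopic \cite[Theorem 1.3]{ADMT}.
\item Let $U\in C^\infty(SM)$. If $FU$ is a polynomial of degree at most two in $v$, then $U(x,v)=U_0(x)+g(Z(x),v)$ for a function $U_0$ and a vector field $Z$ on $M$ \cite{A}. If $FU\in C^\infty(M)$, then $FU=0$ \cite[Theorem B]{DP}.
\item The bundle $E^s\oplus E^u$ is smooth if and only if $\kappa\equiv0$ or $m$ is homogeneous \textup{(\cite{FH} and \cite[Theorem A]{DP})}.
\end{enumerate}
\end{thm}

These results already determine the systems isospectral to a homogeneous one.

\begin{lem}\label{lem:homog}
Let $m,m'\in\cA$, with $m$ homogeneous. Then $m'$ is isospectral to $m$ if and only if $m'$ is homogeneous, the metrics $-K'g'$ and $-Kg$ are isotopic, and $K'+\kappa'^2=K+\kappa^2$.
\end{lem}

\begin{proof}
A homogeneous system is Anosov exactly when $K+\kappa^2<0$. Its closed magnetic geodesics are then equidistant curves of closed geodesics. So it is isospectral to $(g_*,0)$, where $g_*=K(K+\kappa^2)^{-1}g$ has curvature $K+\kappa^2$. This proves sufficiency.

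Suppose that $m'$ is isospectral to $m$. By Theorem \ref{thm:known}(ii) and (v), either $m'$ is homogeneous, or $\kappa'\equiv0$ and we put $g_*'=g'$. In both cases $g_*$ and $g_*'$ are isospectral Anosov metrics, hence isotopic by \cite{GLP}. The stated conditions follow.
\end{proof}

Let $\Phi_t(p)=p\circ d\varphi_t^{-1}$ be the lift of the flow to $T^*SM$. The bundle $\Char=\{p\mid p(F)=0\}$ splits as $E_+^*\oplus E_-^*$, where $E_+^*$ annihilates $\R F\oplus E^u$ and $E_-^*$ annihilates $\R F\oplus E^s$. The line $E_\pm^*$ is expanded exponentially as $t\to\pm\infty$. Put
\[
\cV=\{p\neq0\mid p(V)=0\},\qquad \cC=\cV\cap\Char=\R\beta\setminus0.
\]
By Theorem \ref{thm:known}(i), $\cV$ is disjoint from $E_+^*\cup E_-^*$.

\begin{lem}\label{lem:twist}
Let $v\in SM$, and orient the projective line $\mathbb P(\Char_v)$ using $\omega_v\in\Lambda^2\Char_v$. The map $t\mapsto\R(\varphi_t^*\beta)_v$ is a diffeomorphism from $\R$ onto the open arc running positively from $E_+^*$ to $E_-^*$. In particular, an orbit of $\Phi_t$ meets $\cC$ at most once.
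\end{lem}

\begin{proof}
By \eqref{eq:structure}, $\varphi_t^*\beta\wedge\partial_t\varphi_t^*\beta=\omega$, so the line turns positively with non-zero speed. It never meets the invariant lines $E_\pm^*$. The angles between $\beta$ and $E_\pm^*$ are bounded below on $SM$, so the line tends to $E_\mp^*$ as $t\to\pm\infty$.
\end{proof}

\subsection*{Microlocal Analysis on $SM$}
We write $\|\cdot\|_r$ for the Sobolev norms, chosen to increase with $r$. Scalar pseudodifferential operators act on vector fields componentwise in the frame $X,X^\perp,V$. The first estimate is a form of the radial estimate of Dyatlov and Zworski \cite{DZ}.

\begin{lem}\label{lem:escape}
Given $m\in\cA$, there is $r_0$ such that the following holds for $r\geq r_0$, with constants independent of the smooth vector field $\xi$.
\begin{enumerate}[\upshape(i)]
\item $\|\xi\|_r\leq C(\|L_F\xi\|_r+\|\xi\|_0)$.
\item Let $\mathcal W$ and $\cK_\pm$ be closed conic subsets of $T^*SM\setminus0$ disjoint from $E_+^*\cup E_-^*$. Assume that $\cK_\pm\subset\Char$ and $\Phi_{\pm t}(\cK_\pm)\cap\mathcal W=\emptyset$ for all $t\geq0$. Then there are $A,B\in\Psi^0(SM)$, with $A=1$ microlocally near $\cK_+\cup\cK_-$ and $B=0$ microlocally near $\mathcal W$, such that
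\begin{equation}\label{eq:escape}
\|A\xi\|_r\leq C(\|BL_F\xi\|_r+\|\xi\|_0).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $B$ is elliptic on $\Phi_s(\WF A)$ for $s$ between $0$ and $t$, and that $A'=1$ microlocally near $\Phi_t(\WF A)$. The identity $\xi=\varphi_t^*\xi-\int_0^t\varphi_s^*L_F\xi\,ds$ and Egorov's theorem give
\begin{equation}\label{eq:propagate}
\|A\xi\|_r\leq\|A\varphi_t^*A'\xi\|_r+C_t(\|BL_F\xi\|_r+\|\xi\|_0).
\end{equation}
Assume that $B$ is elliptic on $E_+^*\cup E_-^*$. Let $A_\pm$ equal $1$ microlocally near $E_\pm^*$ and have wave front set in a narrow cone about it. For $\pm t\geq0$, the set $\Phi_t(\WF A_\pm)$ stays in the elliptic set of $B$, and it converges to $E_\pm^*$. There are $\mu_0,\mu_1>0$, depending only on the flow, such that $|\Phi_tp|\geq ce^{\mu_0|t|}|p|$ on $\WF A_\pm$ and $\|d\varphi_{-t}\|\leq Ce^{\mu_1|t|}$. Bounding the principal symbol, we get
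\[
\|A_\pm\varphi_t^*\zeta\|_r\leq Ce^{(\mu_1-r\mu_0)|t|}\|\zeta\|_r+C_t\|\zeta\|_0.
\]
Take $r>\mu_1/\mu_0$ and $|t|$ large. With $A=A'=A_\pm$, the first term on the right of \eqref{eq:propagate} can be absorbed, which proves \eqref{eq:escape} for $A_\pm$. By \eqref{eq:propagate} again, \eqref{eq:escape} holds whenever the flow carries $\WF A$, within the elliptic set of $B$, into the region where $A_+=1$ or into the region where $A_-=1$.

For (i), take $B=1$. A covector which reaches neither region has $p(F)\neq0$, and $L_F$ is elliptic there. A microlocal partition of unity finishes the proof. For (ii), small conic neighborhoods of $\cK_\pm$ converge uniformly to $E_\pm^*$ as $t\to\pm\infty$, so their half-orbits avoid a neighborhood of $\mathcal W$. Choose $B$ elliptic outside that neighborhood.
\end{proof}

For small $\delta>0$ and $w\in C_c^\infty(SM\times(-\delta,\delta))$, define
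\[
R_wU(x)=\int_{S_xM}\int_\R w(v,t)\,U(\varphi_tv)\,dt\,dv,\qquad U\in C^\infty(SM).
\]

\begin{lem}\label{lem:average}
These operators have the following properties.
\begin{enumerate}[\upshape(i)]
\item $R_w\pi^*$ is a classical pseudodifferential operator of order $-1$ on $M$. Its principal symbol at $\eta\in T_x^*M$ is $2\pi|\eta|^{-1}(w(v,0)+w(-v,0))$, where $\pm v$ are the unit vectors in $\ker\eta$.
\item $R_w:H^r(SM)\to H^{r+1/2}(M)$ is bounded for every integer $r\geq0$.
\item $R_w(1-A)$ is smoothing if $A=1$ microlocally near $\bigcup_{(v,t)\in\supp w}\Phi_t(\cC_v)$.
\end{enumerate}
\end{lem}

\begin{proof}
In local polar coordinates, $R_w\pi^*f(x)=\int_{S^1}\int_\R\tilde w(x,\rho,e)f(x+\rho e)\,d\rho\,de$ with $\tilde w$ smooth. Part (i) is the standard symbol computation for such operators \cite[Appendix B]{DPSU}.

Since $R_wR_w^*=R_{w'}\pi^*$ for a weight $w'$ supported in $|t|<2\delta$, part (i) gives (ii) for $r=0$. A derivative of $R_wU$ is a sum of operators of the same form applied to $U$ and its first derivatives, so (ii) follows by induction.

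Finally, $R_w$ is pullback by $(v,t)\mapsto\varphi_tv$ followed by integration along $V$ and $\partial_t$. A covector $p$ at $\varphi_tv$ can therefore contribute to the wave front set only if $\Phi_{-t}p$ annihilates $V$ and $F$. This proves (iii).
\end{proof}

\section{Outline of the Proof of Theorem \ref{thm:main}}\label{sec:outline}

We first need the conjugacies between nearby isospectral systems to be close to the identity.

\begin{lem}\label{lem:small}
If $m_j\to m$ in $\cA$ and each $m_j$ is isospectral to $m$, then there are diffeomorphisms $h_j$ of $SM$ with $h_j^*F_j=F$ and $h_j\to\Id$ in $C^\infty$.
\end{lem}

Fix $m\in\cX\cap\cA$. Let $\cT$ be the Fr\'echet space of pairs $\Delta=(\dot m,\xi)$, where $\dot m=(\dot y,\dot u,\dot\kappa)$ is tangent to $\cX$ and $\xi$ is a smooth vector field on $SM$. We let $\|\Delta\|_r$ be the sum of $|\dot y|$ and the $H^r$ norms of the other entries. Using an auxiliary metric on $SM$, write diffeomorphisms near the identity as $\exp\xi$. For small $\Delta$, put
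\[
\cN(\Delta)=(\exp\xi)^*F_{m+\dot m}-F.
\]
Thus $\cN(\Delta)=0$ says that $\exp\xi$ is a conjugacy. The derivative of $\cN$ at $0$ is
\[
\cL\Delta=\dot F-L_F\xi.
\]
For constants $a,b$, define
\[
\dot m_{a,b}=\big(0,\ a+b\kappa,\ -a\kappa-b(K+2\kappa^2)\big),\qquad \Delta_{a,b}=(\dot m_{a,b},-bX^\perp).
\]
Equations \eqref{eq:structure} and \eqref{eq:Fdot} give $\dot F=-(a+b\kappa)F-b\K V$ for this variation, and hence
\begin{equation}\label{eq:ab}
\cL\Delta_{a,b}=\dot F+b[F,X^\perp]=-(a+2b\kappa)F.
\end{equation}

\begin{lem}\label{lem:kernel}
If $\cL\Delta=\rho F$ with $\rho\in C^\infty(M)$, then $\Delta=\Delta_{a,b}+(0,eF)$ for some constants $a,b,e$. In particular, $\rho=-(a+2b\kappa)$.
\end{lem}

So $\ker\cL$ is spanned by $(0,F)$ when $\kappa$ is not constant. When $\kappa$ is constant there is one more generator, $\Delta_{-2\kappa,1}$, and it has $\dot\kappa=-K$.

Assume now that $m$ is not homogeneous, and let $\bar K$ be the mean of $K$. Define the closed subspace $\cE\subset\cT$ by
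\begin{equation}\label{eq:normal}
\int_{SM}\alpha(\xi)\,\Sigma=0,\qquad\text{and, if $\kappa$ is constant,}\quad\int_M\dot\kappa\,(K-\bar K)\,\Omega=0.
\end{equation}
Then $\cE\cap\ker\cL=0$.

\begin{lem}\label{lem:stability}
For every sufficiently large integer $r$ there is $C$ such that, for all $\Delta\in\cE$,
\[
|\dot y|+\|\dot u\|_{r+1/2}+\|\dot\kappa\|_{r-1/2}+\|\xi\|_{r-1}\leq C\|\cL\Delta\|_r.
\]
In particular, $\cL(\cE)$ is closed in the $C^\infty$ topology.
\end{lem}

This lets us pass from the nonlinear equation to the linear one.

\begin{lem}\label{lem:tangent}
Let $\Delta_j,\Delta_j'\to0$ in $\cT$ with $\Delta_j-\Delta_j'\in\cE$, and let $t_j\geq0$. Suppose that $\|\Delta_j'\|_r^2\leq C_rt_j$ for every $r$, and that
\[
\cN(\Delta_j)-\cN(\Delta_j')=t_jW_j,\qquad W_j\to W\text{ in }C^\infty.
\]
Then $\|\Delta_j-\Delta_j'\|_0\leq Ct_j$ for large $j$. If $t_j>0$ infinitely often, then $W\in\cL(\cE)$.
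\end{lem}

The last lemma is the global part of the argument.

\begin{lem}\label{lem:codim}
Let $m'\in\cA$, and let $h$ be a diffeomorphism of $SM$ homotopic to the identity with $h_*F'=F$. If $m'$ is not isotopic to $m$, then
\[
T=\{\lambda\in C^\infty(M)\mid h_*(\lambda V')\in\cL(\cE)\}
\]
is a closed subspace of infinite codimension.
\end{lem}

To meet the first condition in \eqref{eq:normal}, we will use a \emph{time shift}. Suppose that $m_j\to m$ and $\xi_j\to0$, and compose $\exp\xi_j$ on the left with the time $t$ map of $F_j$. This does not change $(\exp\xi_j)^*F_j$. As a function of small $t$, the new value of $\int\alpha(\xi_j)\Sigma$ converges uniformly, as $j\to\infty$, to a function of the form $t\int\Sigma+O(t^2)$. By the intermediate value theorem, shifts tending to zero make this integral equal to any prescribed sequence tending to zero, for large $j$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
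A homogeneous system is not locally rigid, by Lemma \ref{lem:homog}. Let $m$ be non-homogeneous, and let $m_j\to m$ be isospectral to $m$. We may assume that all these systems lie in $\cX$, and we must show that $m_j=m$ for large $j$. Lemma \ref{lem:small} gives $\Delta_j=(m_j-m,\xi_j)\to0$ with $\cN(\Delta_j)=0$.

If $\kappa$ is not constant, then $\Delta_j\in\cE$ after a time shift. Lemma \ref{lem:tangent}, with $\Delta_j'=0$ and $t_j=0$, gives $\Delta_j=0$ for large $j$.

If $\kappa$ equals a constant $\kappa_0$, we show that the extra element of $\ker\cL$ is obstructed at second order. For $\tilde m\in\cX$, let $Y(\tilde m)$ be the vector $\dot m_{-2\kappa_0,1}$ computed at $\tilde m$. The path
\[
\tilde m_s=m+sY(m)+\tfrac12s^2\,dY_m(Y(m))
\]
satisfies $\partial_s\tilde m_s=Y(\tilde m_s)+O(s^2)$ and $\tilde\kappa_s=\kappa_0-sK+O(s^2)$. Here and below the errors are in $C^\infty$. Let $\Gamma_s$ be the isotopy of $SM$ generated by $-\tilde X_s^\perp$. By \eqref{eq:ab} at $\tilde m_s$,
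\[
\partial_s\big(\Gamma_s^*\tilde F_s\big)=\Gamma_s^*\big(2(\kappa_0-\tilde\kappa_s)\tilde F_s\big)+O(s^2)=2sKF+O(s^2).
\]
Hence $\Delta'(s)=(\tilde m_s-m,\exp^{-1}\Gamma_s)$ is $O(s)$ and satisfies $\cN(\Delta'(s))=s^2KF+O(s^3)$.

The derivative of $\int\tilde\kappa_s(K-\bar K)\Omega$ at $s=0$ is $-\int(K-\bar K)^2\Omega\neq0$. We can therefore choose $s_j\to0$, and then time shifts, so that $\Delta_j-\Delta'(s_j)\in\cE$. Apply Lemma \ref{lem:tangent} with $t_j=s_j^2$ and $W=-KF$. Since $\kappa$ is constant and $K$ is not, Lemma \ref{lem:kernel} shows that $W\notin\cL(\cE)$. So $s_j=0$, and then $\Delta_j=0$, for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Fix $d$. The homogeneous systems form a closed set of the required kind: take any $d$-dimensional space containing no non-zero constant.

Consider the triples $p=(m',m,h)$ in which $m\in\cX\cap\cA$ is non-homogeneous, $m'\in\cA$ is not isotopic to $m$, and $h$ is as in Lemma \ref{lem:codim}. By Theorem \ref{thm:known}(ii) and Lemma \ref{lem:homog}, every remaining non-rigid system is the first entry of such a triple. Split the triples into two sets according to whether the intensity of $m$ is constant, and let $\cP$ be either set. Fix a countable base for the $C^\infty$ topology of $\cP$, and a countable dense set $\mathcal D\subset C^\infty(M)$.

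Let $p\in\cP$. The space $T$ of Lemma \ref{lem:codim} is closed and has infinite codimension, so we can choose $d$ elements of $\mathcal D$ which are independent modulo $T$. Let $E$ be their span. We claim that there are an integer $n$ and a basic neighborhood $\mathcal U$ of $p$ such that
\begin{equation}\label{eq:graph}
\|m''-m'\|_0\leq n\inf_{\lambda\in E}\|m''-m'-(0,\lambda)\|_n
\end{equation}
whenever $m''$ is the first entry of a triple in $\mathcal U$. Here differences of systems are differences of tensors.

If not, there are $(m_j',m_j,h_j)\to p$ in $\cP$ such that $m_j'$ violates \eqref{eq:graph} with $n=j$. Put $t_j=\|m_j'-m'\|_0>0$. Since $E$ has finite dimension, along a subsequence $(m_j'-m')/t_j\to(0,\lambda)$ in $C^\infty$, with $\lambda\in E\setminus0$. Write $h_j=(\exp\xi_j)\circ h$ and $\Delta_j=(m_j-m,\xi_j)$. After a time shift, $\Delta_j\in\cE$; the second condition in \eqref{eq:normal} holds because $\kappa_j$ is constant when $\kappa$ is. Moreover,
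\[
\cN(\Delta_j)/t_j=h_*(F_j'-F')/t_j\longrightarrow h_*(\lambda V').
\]
Lemma \ref{lem:tangent} gives $\lambda\in T$. This contradiction proves the claim.

There are only countably many choices of $(E,n,\mathcal U)$. Any two triples assigned the same choice both lie in $\mathcal U$, so their first entries satisfy \eqref{eq:graph}. Let $\cB$ be the closure in $\cA$ of the set of these first entries. Then \eqref{eq:graph} holds for every pair in $\cB$, so $\cB$ meets each $\{g\}\times(\kappa+E)$ at most once. These are the required sets. They have empty interior in $\cA$ and in each slice $\{g\}\times C^\infty(M)$, which gives the last assertions of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deform}]
The length attached to a free homotopy class is continuous in $s$ and takes countably many values, so the systems are isospectral. By Lemma \ref{lem:homog}, either all of them are homogeneous or none is. If none is, Theorem \ref{thm:main}(a) shows that their representative in $\cX$ is locally constant in $s$, hence constant. If all are, Lemma \ref{lem:homog} shows that the coordinate $y$ of the representative and the number $K_s+\kappa_s^2$ are constant. In both cases the diffeomorphisms carrying the systems into $\cX$, normalized at $s=0$, provide $f_s$. The converse follows from Lemma \ref{lem:homog}.
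\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

It remains to prove the five lemmas. The first uses a theorem of Effros \cite{Effros}: if a Polish group $G$ acts continuously and transitively on a Polish space $O$, then each orbit map $G\to O$ is open.

\begin{proof}[Proof of Lemma \ref{lem:small}]
Let $G$ be the Polish group of smooth diffeomorphisms of $SM$ homotopic to the identity, and let $O$ be the $G$-orbit of $F$ in the space of smooth vector fields. By structural stability, $F$ has an open neighborhood $\mathcal U$ consisting of Anosov fields which are orbit equivalent to $F$ by homeomorphisms near the identity. Let $O'\subset\mathcal U$ consist of the fields for which the continuation of every closed orbit of $F$ has unchanged period and multipliers. This set is closed in $\mathcal U$.

We have $O\cap\mathcal U\subset O'$, because closed orbits are determined by their free homotopy classes. Conversely, for a field in $O'$, the Livshits theorem turns the orbit equivalence into a conjugacy by sliding along orbits. A conjugacy of transitive three-dimensional Anosov flows which preserves multipliers is smooth \cite{LM,Pol} (see also \cite[Section 1.3]{GRH}). Thus $O\cap\mathcal U=O'$.

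Translating by $G$, we see that $O$ is locally closed, hence Polish. By Theorem \ref{thm:known}(ii), $F_j\in O$. Since $F_j\to F$, the theorem of Effros provides the $h_j$.
\end{proof}

The next proof follows the use of a primitive of $\omega$ in \cite{Pat06,MR}, except that the area and the flux are free to vary.

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Let $m_s=m+s\dot m$. By Hodge theory, $\sigma_s=c_sK\Omega+d\theta_s$ for a smooth family of constants $c_s$ and $1$-forms $\theta_s$. Objects without a subscript belong to $s=0$. The form $\tau_s=-\alpha_s-c_s\psi+\pi^*\theta_s$ is a primitive of $\omega_s$, and
\[
\tau(F)=-1-c\kappa+\theta(v),\qquad \dot\tau(F)=-\tfrac12\dot g(v,v)-\dot c\kappa+\dot\theta(v).
\]
Differentiating $\iota_{F_s}\omega_s=0$ and using $\dot F=[F,\xi]+\rho F$, we find
\[
0=\iota_Fd\dot\tau+\iota_{[F,\xi]}\omega=\iota_Fd(\dot\tau+\iota_\xi\omega).
\]
So $d(\dot\tau+\iota_\xi\omega)=a\omega$ for a function $a$. As this form is closed, $Fa=0$, and $a$ is constant by transitivity. Consequently
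\[
\dot\tau+\iota_\xi\omega-a\tau=\pi^*\varrho-dU
\]
for a closed $1$-form $\varrho$ on $M$ and some $U\in C^\infty(SM)$. Put $b=ac-\dot c$. Evaluating on $F$ gives
\[
FU=\tfrac12\dot g(v,v)-(a+b\kappa)-(\dot\theta-a\theta-\varrho)(v).
\]
By Theorem \ref{thm:known}(iv), $U=U_0+g(Z,v)$, and so
\[
FU=\tfrac12(L_Zg)(v,v)+(dU_0-\iota_Z\sigma)(v).
\]
Comparing the parts even in $v$ yields $L_Zg=\dot g-2(a+b\kappa)g$. The right side is tangent to the family $e^{2u}\bar g_y$, so $Z=0$. Hence $\dot y=0$ and $\dot u=a+b\kappa$. The odd parts then yield $d\dot\theta=a\,d\theta$, so
\[
(\dot\kappa+2\dot u\kappa)\Omega=\dot\sigma=\dot cK\Omega+a(\sigma-cK\Omega)=(a\kappa-bK)\Omega.
\]
This says that $\dot m=\dot m_{a,b}$.

Let $\xi'=\xi+bX^\perp$. By \eqref{eq:ab}, $L_F\xi'=-(\rho+a+2b\kappa)F$. Thus $\xi'$ defines a bounded invariant section of $TSM/\R F$, which vanishes by hyperbolicity. So $\xi'=eF$ for a smooth function $e$ with $Fe\in C^\infty(M)$. By Theorem \ref{thm:known}(iv), $Fe=0$, and $e$ is constant.
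\end{proof}

Stability estimates for the scalar magnetic ray transform appear in \cite{MTR}. Here we need one for vector fields, and the precise Sobolev exponents will matter in Lemma \ref{lem:codim}.

\begin{proof}[Proof of Lemma \ref{lem:stability}]
We first show that, for all large integers $r$ and all $\Delta\in\cT$,
\begin{equation}\label{eq:apriori}
\|\dot u\|_{r+1/2}+\|\dot\kappa\|_{r-1/2}+\|\xi\|_{r-1}\leq C(\|\cL\Delta\|_r+\|\Delta\|_0).
\end{equation}
The contribution of $\dot y$ to $\dot F$ is bounded by $C|\dot y|$ in every norm. We may therefore assume that $\dot y=0$, so that \eqref{eq:Fdot} holds.

Let $\chi\in C_c^\infty(-\delta,\delta)$ equal $1$ near $0$. For $e\in C^\infty(SM)$ and a vector field $\zeta$, set
\[
P_e\zeta(x)=\int_{S_xM}\int_\R\chi(t)\,e\,\nu(\varphi_t^*\zeta)\,dt\,dv,
\]
and define $Q_e$ in the same way with $\chi'$ in place of $\chi$. Both are sums of operators $R_w$ applied to the components of $\zeta$. Integration by parts in $t$ gives
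\[
P_e\dot F=P_e\cL\Delta-Q_e\xi.
\]
Let $\cK_\pm$ be the union of the sets $\Phi_t(\cC)$ with $t\in\supp\chi'$ and $\pm t>0$. By Lemma \ref{lem:twist}, we can apply Lemma \ref{lem:escape}(ii) with $\mathcal W=\cV$. Since $B$ vanishes microlocally near $\cV$, the map $(\dot u,\dot\kappa)\mapsto B\dot F$ is smoothing. Hence $\|A\xi\|_r\leq C(\|\cL\Delta\|_r+\|\Delta\|_0)$. Lemma \ref{lem:average}(ii) and (iii) now give
\begin{equation}\label{eq:Pe}
\|P_e\dot F\|_{r+1/2}\leq C(\|\cL\Delta\|_r+\|\Delta\|_0).
\end{equation}

Since $\nu(F)=0$ and $\nu(V)=1$, we have $P_e\dot F=R_w(X^\perp\dot u+\kappa\dot u+\dot\kappa)$ with $w(\cdot,0)=e$. Also $X^\perp\dot u=d\dot u(iv)$. By Lemma \ref{lem:average}(i), $P_e\dot F$ is an operator of order $0$ applied to $\dot u$ plus an operator of order $-1$ applied to $\dot\kappa$. For a vector field $Z$ on $M$, their principal symbols are
\[
\Big(0,\ \frac{4\pi}{|\eta|}\Big)\quad\text{if }e=1,\qquad
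\Big(\frac{4\pi\sqrt{-1}\,\eta(Z)}{|\eta|},\ 0\Big)\quad\text{if }e=g(iv,Z).
\]
Let $Z$ run over finitely many fields spanning every tangent space. The resulting system has injective symbol, so the elliptic estimate and \eqref{eq:Pe} bound the first two terms of \eqref{eq:apriori}. These control $\|\dot F\|_{r-1}$, and Lemma \ref{lem:escape}(i) then bounds the third term.

It remains to find $j$ such that $\|\Delta\|_0\leq j\|\cL\Delta\|_j$ on $\cE$. If there is none, we have $\Delta_j\in\cE$ with $\|\Delta_j\|_0=1$ and $\cL\Delta_j\to0$ in $C^\infty$. By \eqref{eq:apriori}, this sequence is bounded in every Sobolev norm. A subsequence then converges in $\cT$ to a non-zero element of $\cE\cap\ker\cL$, which is impossible.
\end{proof}

We absorb the nonlinear terms by interpolation, as in Guillarmou and Lefeuvre \cite{GL}.

\begin{proof}[Proof of Lemma \ref{lem:tangent}]
Put $D_j=\Delta_j-\Delta_j'$ and $\epsilon_j=\|D_j\|_0$. For each $r$, Taylor's formula and Sobolev embedding give an $n$ such that
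\[
\|t_jW_j-\cL D_j\|_r\leq C(\|D_j\|_n+\|\Delta_j'\|_n)\|D_j\|_n
\]
for large $j$. By interpolation, $\|D_j\|_n^2\leq C\epsilon_j\|D_j\|_{2n}$, and $\|D_j\|_{2n}\to0$. Together with $\|\Delta_j'\|_n^2\leq Ct_j$, this gives
\[
\|t_jW_j-\cL D_j\|_r\leq o(1)\,(\epsilon_j+t_j).
\]
For $r$ large, Lemma \ref{lem:stability} yields $\epsilon_j\leq Ct_j+o(1)\epsilon_j$, so $\epsilon_j\leq Ct_j$ for large $j$. Along the indices with $t_j>0$ we then have $\cL(D_j/t_j)\to W$ in every $H^r$. Since $\cL(\cE)$ is closed, it contains $W$.
\end{proof}

Finally, we compare the vertical directions of two conjugate systems. Following the image of a vertical vector until its normal Jacobi field vanishes is an idea used by Croke \cite{Croke} for geodesic flows.

\begin{proof}[Proof of Lemma \ref{lem:codim}]
The space $T$ is closed because $\cL(\cE)$ is. Push every object attached to $m'$ forward by $h$, including the projection $\pi'$, and keep the primes. Then $F'=F$. By transitivity $\Sigma=J\Sigma'$ for a constant $J$, and integration gives $J=\Area(g)/\Area(g')$. Hence $\omega=J\omega'$ with $J>0$.

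It follows that the arcs in Lemma \ref{lem:twist} are the same for the two systems. So there is a unique smooth function $\ell$ on $SM$ such that $(\varphi_t^*\beta)_v$ is a multiple of $\beta_v'$ for $t=\ell(v)$. Define
\[
H(v)=\varphi_{\ell(v)}(v),\qquad z(v)=\alpha\big(d\varphi_t(V'(v))\big)\big|_{t=\ell(v)}.
\]
At time $\ell(v)$, the flow carries $V'$ into the plane spanned by $V$ and $F$, and $z$ is the component along $F$.

\emph{Step 1: $z$ does not vanish identically.} Suppose that $z\equiv0$. Since $\beta$ and $\omega$ annihilate $F$, the form $H^*\beta$ is a multiple of $\beta'$, and $H^*\omega=\omega$. The $1$-form $\Theta=H^*\alpha-\alpha'-d\ell$ satisfies $\Theta(F)=0$ and $\Theta(V')=z=0$. Thus $\Theta=e\beta'$ for a function $e$. By \eqref{eq:structure},
\[
(Fe)\beta'+e\nu'=L_F\Theta=\iota_Fd\Theta=(1+F\ell)H^*(\kappa\beta)-\kappa'\beta'.
\]
The right side is a multiple of $\beta'$, so $e=0$ and $H^*\alpha=\alpha'+d\ell$. As $H$ is homotopic to the identity, Stokes' theorem gives $\int\alpha\wedge d\alpha=\int\alpha'\wedge d\alpha'$. The areas are therefore equal, and $J=1$. Consequently
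\[
(\pi\circ H)^*\sigma=H^*(\omega+d\alpha)=\omega'+d\alpha'=\pi'^*\sigma'.
\]
Let $x\in M$ satisfy $\sigma_x'\neq0$. Along the fiber $\pi'^{-1}(x)$, the last identity shows that $d(\pi\circ H)$ has kernel $\R V'$. So $H$ maps this fiber into a fiber of $\pi$. It does so with degree one, because $H$ and $h$ are homotopic to the identity and the fiber class is central of infinite order in $\pi_1(SM)$. Therefore
\[
2\pi\int_M\sigma=\int_{SM}H^*(\psi\wedge\pi^*\sigma)=\int_M\Big(\int_{\pi'^{-1}(x)}H^*\psi\Big)\sigma'=2\pi\int_M\sigma'.
\]
The fluxes are equal as well. By Theorem \ref{thm:known}(iii) the systems are isotopic, contrary to our assumption.

\emph{Step 2: oscillating test forms.} Choose a non-periodic point $v'$ with $z(v')\neq0$. Put $v=H(v')$ and $L=|\ell(v')|+3$. Take a flow box $\mathbb D\times[-L,L]$, where $\mathbb D$ is a small disc, in which $F=\partial_t$ and $v'=(0,0)$. Let $\Psi$ be a real function on the box, independent of $t$, with $d\Psi=\beta'$ at $v'$. By the definition of $\ell$, $d\Psi$ is a non-zero multiple of $\beta$ at $v$. A generic choice of the Hessian of $\Psi$ at $0\in\mathbb D$ ensures that
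\[
V'V'\Psi(v')\neq0,\qquad VV\Psi(v)\neq0.
\]
At $v$ we have $V\Psi=0$ and $FV\Psi=-X^\perp\Psi\neq0$. Along each orbit in the box, $d\Psi$ is an orbit of $\Phi_t$, so $V\Psi$ vanishes at most once by Lemma \ref{lem:twist}. After shrinking $\mathbb D$, the set $\Pi=\{V\Psi=0\}$ is thus a graph over $\mathbb D$ contained in a small neighborhood of $v$. Similarly, $\Pi'=\{V'\Psi=0\}$ is a graph near $v'$.

Let $\hat\alpha$ be the flow-invariant $1$-form on the box which equals $\alpha$ at the points of $\Pi$. Then
\begin{equation}\label{eq:polar}
\hat\alpha(V)=0\ \text{ on }\Pi,\qquad \hat\alpha(V')(v')=z(v')\neq0.
\end{equation}
Choose $\chi_1\in C_c^\infty(\mathbb D)$ with $\chi_1(0)=1$, and $\chi_2\in C_c^\infty(-L,L)$ equal to $1$ on $[-L+1,L-1]$. For $k\to\infty$, set
\[
\vartheta_k=\chi_1\chi_2\,e^{\sqrt{-1}\,k\Psi}\hat\alpha,\qquad\text{so that}\qquad L_F\vartheta_k=\chi_1\chi_2'\,e^{\sqrt{-1}\,k\Psi}\hat\alpha.
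\]

For a smooth function $q$ compactly supported in the box, let $I_k(q)$ be the integral of $e^{\sqrt{-1}\,k\Psi}q$ over the fibers of $\pi$. The critical points of $\Psi$ on the fibers are non-degenerate and form $\Pi$, which is also a graph over a neighborhood of $\pi(v)$. By stationary phase,
\[
I_k(q)=k^{-1/2}e^{\sqrt{-1}\,kS}(q_0+k^{-1}q_{1,k})+O(k^{-\infty}).
\]
Here $S$ is the critical value, $q_0$ is $q|_\Pi$ times a nowhere vanishing function, and $q_{1,k}$ is bounded in $C^\infty$ with fixed compact support. We have $dS\neq0$, since $\pi^*dS=d\Psi$ on $\Pi$. Hence, for $s\geq0$,
\begin{equation}\label{eq:phase}
\|I_k(q)\|_{-s}=O(k^{-s-1/2}),\qquad \|I_k(q)\|_{-s}=O(k^{-s-3/2})\ \text{ if }q|_\Pi=0.
\end{equation}
The same expansion holds for $\pi'$. By \eqref{eq:polar}, the integral $G_k$ of $\vartheta_k(V')$ over the fibers of $\pi'$ has a non-zero leading term. So, for large $k$,
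\begin{equation}\label{eq:lower}
\|G_k\|_{-s}\geq c_s\,k^{-s-1/2},\qquad c_s>0.
\end{equation}

\emph{Step 3: an estimate on $T$.} Fix a large integer $r$. Let $\lambda\in T$ and write $\lambda V'=\cL\Delta$ with $\Delta\in\cE$, where $\lambda$ stands for $\lambda\circ\pi'$. Lemma \ref{lem:stability} gives
\begin{equation}\label{eq:bounds}
|\dot y|+\|\dot u\|_{r+1/2}+\|\dot\kappa\|_{r-1/2}+\|\xi\|_0\leq C\|\lambda\|_r.
\end{equation}
Pairing the equation with $\vartheta_k$ and integrating by parts, we get
\begin{equation}\label{eq:pairing}
J\int_M\lambda G_k\,\Omega'=\int_{SM}\vartheta_k(\dot F)\,\Sigma+\int_{SM}(L_F\vartheta_k)(\xi)\,\Sigma.
\end{equation}

In the first integral on the right, $\dot y$ contributes $O(k^{-\infty})|\dot y|$. The rest of $\dot F$ is given by \eqref{eq:Fdot}. We use the first bound in \eqref{eq:phase} for its $F$ component. For its $V$ component we may use the second bound, by \eqref{eq:polar}. The total is at most
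\[
Ck^{-r-1}\big(\|\dot u\|_{r+1/2}+\|d\dot u\|_{r-1/2}+\|\dot\kappa\|_{r-1/2}\big)\leq Ck^{-r-1}\|\lambda\|_r.
\]

For the second integral, let $\cK_\pm$ consist of the non-zero multiples of $d\Psi$ at the points of $\supp(\chi_1\chi_2')$ with $\pm t>0$. The orbits through $\cK_+$ have already met both $\cC$ and $\cC'$, and those through $\cK_-$ will meet both later. By Lemma \ref{lem:twist}, we can apply Lemma \ref{lem:escape}(ii) with $\mathcal W=\cV\cup\cV'$ and exponent $r+1$. Now $BL_F\xi=B\dot F-B(\lambda V')$ is a smoothing operator applied to $(\dot m,\lambda)$. So \eqref{eq:bounds} gives $\|A\xi\|_{r+1}\leq C\|\lambda\|_r$. We have $\|L_F\vartheta_k\|_{-r-1}=O(k^{-r-1})$, and the transpose of $1-A$ sends $L_F\vartheta_k$ to $O(k^{-\infty})$. Thus this integral is also at most $Ck^{-r-1}\|\lambda\|_r$. By \eqref{eq:pairing},
\begin{equation}\label{eq:upper}
\Big|\int_M\lambda G_k\,\Omega'\Big|\leq Ck^{-r-1}\|\lambda\|_r\qquad\text{for all }\lambda\in T.
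\end{equation}

Suppose that $T$ has finite codimension. Then its closure in $H^r(M)$ has a finite-dimensional complement spanned by smooth functions, and each of these pairs with $G_k$ to give $O(k^{-\infty})$. So \eqref{eq:upper} extends to all of $H^r(M)$, that is, $\|G_k\|_{-r}=O(k^{-r-1})$. This contradicts \eqref{eq:lower}.
\end{proof}

\begin{thebibliography}{ADMT26}

\bibitem[Ain15]{A} G. Ainsworth, \emph{The magnetic ray transform on Anosov surfaces}, Discrete Contin. Dyn. Syst. 35 (2015), 1801--1816.

\bibitem[ADMT26]{ADMT} V. Assenza, J. De Simoi, J. Marshall Reber, and I. Terek, \emph{Marked length spectrum rigidity for Anosov magnetic surfaces}, Adv. Math. (2026); arXiv:2409.20545.

\bibitem[BMR26]{BMR} L.-B. Beaufort, S. Mu\~noz-Thon, and S. Richardson, \emph{Marked magnetic action rigidity}, arXiv:2604.08262.

\bibitem[Cro90]{Croke} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990), 150--169.

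\bibitem[DP05]{DP} N. Dairbekov and G. Paternain, \emph{Longitudinal KAM-cocycles and action spectra of magnetic flows}, Math. Res. Lett. 12 (2005), 719--729.

\bibitem[DPSU07]{DPSU} N. Dairbekov, G. Paternain, P. Stefanov, and G. Uhlmann, \emph{The boundary rigidity problem in the presence of a magnetic field}, Adv. Math. 216 (2007), 535--609.

\bibitem[DZ16]{DZ} S. Dyatlov and M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 543--577.

\bibitem[EE69]{EE} C. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969), 19--43.

\bibitem[EC25]{EC} J. Echevarr\'ia Cuesta, \emph{Smooth orbit equivalence rigidity for dissipative geodesic flows}, Ergodic Theory Dynam. Systems (2025); arXiv:2406.00607.

\bibitem[Eff65]{Effros} E. Effros, \emph{Transformation groups and $C^*$-algebras}, Ann. of Math. 81 (1965), 38--55.

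\bibitem[FH03]{FH} P. Foulon and B. Hasselblatt, \emph{Zygmund strong foliations}, Israel J. Math. 138 (2003), 157--169.

\bibitem[Ghy84]{Ghys} \'E. Ghys, \emph{Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems 4 (1984), 67--80.

\bibitem[GRH22]{GRH} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for $3$-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity}, arXiv:2210.02295.

\bibitem[Gro99]{Gro} S. Grognet, \emph{Flots magn\'etiques en courbure n\'egative}, Ergodic Theory Dynam. Systems 19 (1999), 413--436.

\bibitem[GL19]{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019), 321--344.

\bibitem[GLP25]{GLP} C. Guillarmou, T. Lefeuvre, and G. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. 174 (2025).

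\bibitem[GK80]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology 19 (1980), 301--312.

\bibitem[LM88]{LM} R. de la Llave and R. Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems IV}, Comm. Math. Phys. 116 (1988), 185--192.

\bibitem[MR22]{MR} J. Marshall Reber, \emph{Deformative magnetic marked length spectrum rigidity}, arXiv:2211.01865.

\bibitem[MTR25]{MTR} S. Mu\~noz-Thon and S. Richardson, \emph{Guillarmou's normal operator for magnetic and thermostat flows}, arXiv:2512.23106.

\bibitem[Pat94]{Pat94} G. Paternain, \emph{On Anosov energy levels of Hamiltonians on twisted cotangent bundles}, Bol. Soc. Brasil. Mat. 25 (1994), 207--211.

\bibitem[Pat06]{Pat06} G. Paternain, \emph{Magnetic rigidity of horocycle flows}, Pacific J. Math. 225 (2006), 301--323.

\bibitem[PP94]{PP} G. Paternain and M. Paternain, \emph{On Anosov energy levels of convex Hamiltonian systems}, Math. Z. 217 (1994), 367--376.

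\bibitem[Pol88]{Pol} M. Pollicott, \emph{$C^r$-rigidity theorems for hyperbolic flows}, Israel J. Math. 61 (1988), 14--28.

\bibitem[Tro92]{Tromba} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem[Woj00]{W} M. Wojtkowski, \emph{Magnetic flows and Gaussian thermostats on manifolds of negative curvature}, Fund. Math. 163 (2000), 177--191.

\end{thebibliography}

\end{document}
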